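\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage[linktocpage]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\kk}{\Bbbk}
\newcommand{\bb}{\mathbb}
\newcommand{\s}{\mathcal}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dlog}{d\log}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\title{Tropical duality for affine log Calabi-Yau varieties}
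\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a smooth affine log Calabi-Yau variety with maximal boundary, of any dimension, and let $V$ be its Keel-White-Yu mirror. We show that the integral points of the tropicalization $V^{\trop}$ label a basis of regular functions on $U$. Evaluating this basis on the valuations in $U^{\trop}$ gives the same pairing as evaluating the theta functions of $V$ on the valuations in $V^{\trop}$. Every integral point outside codimension two occurs as a label, and an example shows that points in codimension two can be missed. We obtain the conjectured valuative independence of the theta basis of $V$, theta reciprocity when $V$ is smooth, and a characterization of the tropicalizations of regular functions by convexity. No cluster structure or open torus is assumed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
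\tableofcontents

\section{Introduction}

The aim of this paper is to extend the duality between the characters and cocharacters of a torus to all smooth affine log Calabi-Yau varieties with maximal boundary. Fock and Goncharov \cite{FG} conjectured such a duality for cluster varieties, and Gross, Hacking and Keel \cite[Conjecture 0.6]{GHK} conjectured it in general. These varieties should come in mirror pairs $(U,V)$, with the boundary divisors of each labelling a basis of functions on the other. One direction is built into the construction of the mirror, since $\s{O}(V)$ is defined to have a basis labelled by the boundary divisors of $U$. We prove the other direction, and we show that the two labellings are compatible with valuations.

\subsection{Main Results}\label{Results}

The tropicalization $U^{\trop}$ is a cone complex whose points are valuations on the function field of $U$; see \S\ref{Setup}. Keel, White and Yu \cite{KWY} count non-archimedean disks in $U$ to define a mirror family. We let $V$ be any fiber over the open torus of its base, so that
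\[
\s{O}(V)=\bigoplus_{v\in U^{\trop}(\bb{Z})}\kk\cdot\vartheta_v .
\]
The variety $V$ is again log Calabi-Yau, though possibly singular, and has its own tropicalization $V^{\trop}$. Following Mandel \cite{Man}, we consider the pairing
\[
\langle v,w\rangle:=w(\vartheta_v),\qquad v\in U^{\trop}(\bb{Z}),\quad w\in V^{\trop}.
\]

A basis $(\theta_q)_{q\in I}$ of $\s{O}(U)$ is \emph{valuatively independent} if $v(\sum c_q\theta_q)=\min_{c_q\neq0}v(\theta_q)$ for all $v\in U^{\trop}$. Blum and Liu \cite{BL} proved that such bases exist. They are not unique, but the functions $v\mapsto v(\theta_q)$ are. The index set $I$ is an abstract set in their construction. Our main theorem identifies it.

\begin{thm}[\ref{Duality}]\label{DualityIntro}
Let $(\theta_q)_{q\in I}$ be a valuatively independent basis of $\s{O}(U)$.
\begin{enumerate}
\item The theta functions $\vartheta_v$ are a valuatively independent basis of $\s{O}(V)$.
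\item For each $q\in I$ there is a unique $w_q\in V^{\trop}(\bb{Z})$ such that
\[
v(\theta_q)=w_q(\vartheta_v)\qquad\text{for all }v\in U^{\trop}(\bb{Z}).
\]
\item The map $q\mapsto w_q$ is injective. Its image contains every integral point outside a polyhedral subset of codimension two, and it contains $d\cdot V^{\trop}(\bb{Z})$ for some $d\geq1$.
\end{enumerate}
\end{thm}

In particular, the rays of rational slope in $V^{\trop}$ correspond exactly to the nonzero tropicalizations of the $\theta_q$, up to scaling. The exceptional set in (3) cannot be removed. In Example \ref{Missing} we give a threefold $U$ and an integral point $w$ for which $\langle\cdot,w\rangle$ is not the tropicalization of any regular function on $U$.

When $V$ is smooth one can form its mirror and obtain a second pairing. The two pairings agree. This symmetry is often called theta reciprocity.

\begin{thm}[\ref{Symmetry}]\label{SymmetryIntro}
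Suppose $V$ is smooth, and let $U'$ be a mirror of $V$, with theta functions $\vartheta'_w$. There is a unique bijection $v\mapsto v'$ from $U^{\trop}(\bb{Z})$ to $(U')^{\trop}(\bb{Z})$ such that $v'(\vartheta'_w)=w(\vartheta_v)$ for all $w\in V^{\trop}(\bb{Z})$.
\end{thm}

Call an integral piecewise linear function $\psi$ on $U^{\trop}$ \emph{tropical} if $\psi(Q)\geq\psi(P_1)+\psi(P_2)$ whenever some disk contributes $\vartheta_Q$ to the product $\vartheta_{P_1}\vartheta_{P_2}$. This is convexity along broken lines, in the form that only refers to the structure constants. Mandel classified the tropical functions of a surface and conjectured that the classification extends to other log Calabi-Yau varieties \cite[\S4]{Man}. It does, up to the integer $d$ above.

\begin{thm}[\ref{TropicalFunctions}]\label{TropicalIntro}
An integral piecewise linear function $\psi$ on $U^{\trop}$ is tropical if and only if $d\psi$ is the tropicalization of a regular function on $U$. The indecomposable tropical functions are exactly the functions $\langle\cdot,w\rangle$ with $w\in V^{\trop}(\bb{Z})$.
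\end{thm}

We do not prove that $U$ itself is a fiber of the double mirror family, and we do not single out one valuatively independent basis of $\s{O}(U)$.

\subsection{Setup}\label{Setup}

The field $\kk$ is algebraically closed of characteristic $0$. A rational top form $\Omega$ assigns to a divisorial valuation $v=c\cdot\ord_E$ the log discrepancy $A_\Omega(v)=c(1+\ord_E\Omega)$. We count the trivial valuation as divisorial.

Throughout, $U$ is a smooth connected affine variety of dimension $n$ with a nowhere vanishing $n$-form $\Omega$. We fix a projective simple normal crossings compactification $(Y,D)$ and an effective ample divisor $H$ with support $D$. We assume that $U$ is \emph{log Calabi-Yau}, meaning that $\Omega^{m}$ spans $H^0(Y,m(K_Y+D))$ for all $m\geq1$. A component of $D$ is \emph{essential} if $\Omega$ has a pole along it. We assume that $U$ has \emph{maximal boundary}, meaning that some $n$ essential components meet.

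Let $\Sigma$ be the dual cone complex of the essential components. Its support $U^{\trop}$ is the set of valuations of log discrepancy zero, with the topology of pointwise convergence. The integer-valued ones form $U^{\trop}(\bb{Z})$. They are the multiples of the orders of vanishing along essential divisors of toric blowups of $Y$, that is, of iterated blowups along essential strata. For $0\neq f\in\s{O}(U)$ we write $f^{\trop}(v):=v(f)$. This is an integral piecewise linear function on $U^{\trop}$.

We use two standard facts on both sides of the mirror.
\begin{enumerate}[label=(F\arabic*)]
\item\label{Gauss} Let $T$ be a torus with coordinates $t_1,\dots,t_r$, and put $\dlog t=\bigwedge_i\dlog t_i$. The $T$-invariant divisorial valuations on $X\times T$ are the Gauss extensions $\tilde v(\sum f_bt^b)=\min_b(v(f_b)+c\cdot b)$ of divisorial valuations $v$ on $X$, with $c$ commensurable to $v$. They satisfy $A_{\Omega\wedge\dlog t}(\tilde v)=A_\Omega(v)$; cf.\ \cite[\S4]{BHJ}.
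\item\label{Adjunction} Let $(t_1,\dots,t_r):X\to\bb{A}^r$ be flat, with $X$ Gorenstein. The fiber over $0$ is semi-log-canonical (slc) if and only if the pair $(X,\divi(t_1\cdots t_r))$ is slc near that fiber \cite[Theorem 4.54]{Kol23}.
\end{enumerate}

\subsection*{Outline of the Paper}

\subsection{Linear Charts}
In \S\ref{Charts} we degenerate $U$ along a finite set $S$ of boundary divisors, using the multi-Rees algebras of Blum and Liu. Each component $Z$ of the central fiber gives an injection $\ell_Z$ from a convex cone $C_Z$ into $U^{\trop}$. Its image contains all of $S$, even when the divisors in $S$ are far apart. These charts take the place of the seeds of a cluster variety. A lattice point count shows that they fill up $U^{\trop}$ as $S$ grows. It follows that for large $S$ the central fiber is a union of toric varieties, and that $I$ is a set of lattice points in a finite fan $B$.

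\subsection{Extremal Disks}
In \S\ref{Disks} we recall the construction of $V$ and compute the structure constants that correspond to addition in a chart.

\begin{thm}[\ref{Extremal}]
For $S$ large and lattice points $\nu_1,\nu_2\in C_Z$, exactly one disk contributes $\vartheta_{\ell_Z(\nu_1+\nu_2)}$ to the product $\vartheta_{\ell_Z(\nu_1)}\vartheta_{\ell_Z(\nu_2)}$.
\end{thm}

The disk is a piece of a rational curve in a torus, carried into $U$ by convergent series attached to $Z$.

\subsection{The Dual Pairing}
In \S\ref{Pairing} we use these disks to show that each point of $B$ defines a valuation on $\s{O}(V)$. A degeneration of $V$ shows that this valuation lies in $V^{\trop}$. The resulting map $B\to V^{\trop}$ is injective, and it is surjective because $B$ has no boundary. In \S\ref{Applications} we apply the duality to convex functions, line bundles and Minkowski sums.

\subsection{Relation to Earlier Work}
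For surfaces, the pairing, its symmetry and the classification of tropical functions are due to Mandel \cite{Man}, and the double mirror theorem is proved by Lai and Zhou \cite{LZ}. For cluster varieties, valuative independence and reciprocity were conjectured in \cite[\S9]{GHKK} and proved by Cheung, Magee, Mandel and Muller \cite{CMMM}, who also suggest that their argument for valuative independence should extend to the mirrors of \cite{KWY}. Recently Fei \cite{Fei} proved reciprocity for smooth upper Laurent phenomenon algebras having a seed with a polynomial corner. His proof, like ours, produces a disk responsible for an extremal coefficient. All of these results make use of an open torus.

In our generality, valuative independence and the symmetry of the pairing were conjectured in \cite{KWY}; they are cited as Conjecture 13.6 in \cite{BL,CMMM} and as Conjecture 21.6 in \cite{Fei}. Keel, White and Yu also proposed that a tropical theta function of $U$ should give an irreducible boundary divisor of $V$ through a Rees construction. We carry this out in \S\ref{MirrorTrop}. Blum and Liu \cite{BL} expected their functions to agree with the tropical theta functions of mirror symmetry, and Theorem \ref{DualityIntro} confirms this for every mirror of a smooth $U$.

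\section{Linear Charts on the Tropicalization of $U$}\label{Charts}

This section involves only $U$. Write $A=\s{O}(U)$.

\subsection{Valuatively Independent Bases}

\begin{lem}\label{Model}
There is a normal projective compactification $(Y_0,D_0)$ of $U$ which is log canonical, has $\divi\Omega=-D_0$, and carries an effective ample Cartier divisor $H_0$ with support $D_0$.
\end{lem}
\begin{proof}
The divisor $E=\divi\Omega+D$ is effective, is supported on $D$, and has Iitaka dimension $0$. For small $\epsilon>0$ and general $H'\sim_{\bb{Q}}\epsilon H$, the pair $(Y,D-\epsilon H+H')$ is klt with big boundary, and its log canonical class is $E$. By \cite{BCHM} its minimal model program with scaling of $H$ ends in a good minimal model, on which $E$ is contracted. Hence for small rational $\delta>0$ the divisor $E+\delta H$ has an ample model $Y_0$ on which $E$ is contracted. Since $E+\delta H$ has support $D$, the locus in $Y_0$ where its tautological section is nonzero is $\Spec A$. So $\divi\Omega=-D_0$, and the log discrepancies of $(Y_0,D_0)$ are the numbers $A_\Omega(v)\geq0$.
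\end{proof}

By \cite[Theorem 1.1]{BL}, an affine variety with such a compactification has a valuatively independent basis. Fix one, $(\theta_q)_{q\in I}$, and put $\varphi_q:=\theta_q^{\trop}$. The next observation also appears in \cite{BL}.

\begin{lem}\label{Distinct}
If $q\neq q'$, then $\varphi_q$ and $\varphi_{q'}$ do not agree on any $n$-dimensional subset of $U^{\trop}$.
\end{lem}
\begin{proof}
Otherwise they agree at a valuation $v$ of rational rank $n$. Its residue field is $\kk$, so $v(\theta_q-c\theta_{q'})>v(\theta_q)$ for some $c\in\kk$. This contradicts valuative independence.
\end{proof}

\subsection{Degenerations of $U$}\label{Rees}

Let $S$ be a finite set of primitive points of $U^{\trop}(\bb{Z})$. We always assume that $S$ contains the components of $D_0$. For $a\in\bb{Z}^S$ let $F^a=\{f\in A\mid v(f)\geq a_v\text{ for all }v\in S\}$, and define
\[
R_S:=\bigoplus_{a\in\bb{Z}^S}F^a\,t^{-a}\subset A[t_v^{\pm1}:v\in S],\qquad X_S:=\Spec R_S/(t_v:v\in S).
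\]
We grade by $\deg(ft^{-a})=a$. Put $a(q):=(\varphi_q(v))_{v\in S}$. By valuative independence, $R_S$ is a free $\kk[t]$-module with basis $\theta_qt^{-a(q)}$. So the images of these elements form a basis of $\s{O}(X_S)$.

\begin{lem}\label{slc}
The ring $R_S$ is finitely generated. The scheme $X_S$ is slc of pure dimension $n$, and its dualizing sheaf has a torus invariant generator.
\end{lem}
\begin{proof}
This is the argument of \cite{BL} in the form we need. For small $\epsilon>0$ the pair $(Y_0,D_0-\epsilon H_0)$ is klt and log Fano, and each $v\in S$ has log discrepancy less than $1$. By \cite[Corollaries 1.4.3 and 1.3.2]{BCHM}, the divisors in $S$ can be extracted on a $\bb{Q}$-factorial Mori dream space. The ring $R_S$ is the multisection ring of these divisors, so it is finitely generated and normal.

The ideal $t_vR_S$ is prime. Its valuation is the Gauss extension of $v$ which has value $1$ on $t_v$ and $0$ on the other variables. By \ref{Gauss}, the form $\Omega\wedge\dlog t$ has divisor $-\sum_v\divi t_v$ on $\Spec R_S$, and all of its log discrepancies are nonnegative. Thus $(\Spec R_S,\sum_v\divi t_v)$ is log canonical. The complement of this Cartier boundary is smooth, so $\Spec R_S$ is klt, and therefore Gorenstein. Now apply \ref{Adjunction}. The residue of $\Omega\wedge\dlog t$ is the invariant generator.
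\end{proof}

In particular $X_S$ is reduced, satisfies Serre's condition $S_2$, and is smooth or nodal in codimension one.

\subsection{The Chart of a Component}\label{ChartDef}

Let $Z$ be an irreducible component of $X_S$, with homogeneous prime $\fp\subset R_S$. We say that $\theta_q$ \emph{survives} on $Z$ if $\theta_qt^{-a(q)}\notin\fp$. Since $X_S$ is reduced, each $\theta_q$ survives on some component. The degrees $a(q)$ of those surviving on $Z$ form a finitely generated monoid $\Gamma_Z$. Let $M_Z\subset\bb{Z}^S$ be the group it generates, and let $N_Z$ be the dual lattice. Restriction of linear forms gives a surjection $\bb{R}^S\to N_Z\otimes\bb{R}$. Let $C_Z$ be the image of $\bb{R}^S_{\geq0}$, a rational polyhedral cone of full dimension.

Let $R_{(\fp)}$ be obtained from $R_S$ by inverting the homogeneous elements outside $\fp$. Since $X_S$ is reduced, the $t_v$ generate its unique maximal homogeneous ideal, and they are regular parameters at $\fp$. Write each element of a basis of $M_Z$ as a difference of elements of $\Gamma_Z$, and take the corresponding ratio of surviving $\theta_q$'s. This defines a homomorphism
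\[
M_Z\to\kk(U)^\times,\qquad m\mapsto z^m,
\]
for which $z^mt^{-m}$ is a unit of $R_{(\fp)}$ of degree $m$. A homogeneous element of $R_{(\fp)}$ is either a unit or a combination of the $t_v$ with homogeneous coefficients. Iterating this alternative expands each $f\in F^a$ as
\begin{equation}\label{Expansion}
f=\sum_{m\in M_Z\cap(a+\bb{N}^S)}c_mz^m,
\end{equation}
where each $c_m$ is zero or a unit of degree zero. The series converges $t$-adically after multiplication by $t^{-a}$.

For $\alpha\in\bb{R}_{\geq0}^S$, consider the monomial valuation at $\fp$ with values $\alpha_v$ on $t_v$. Its value on $f$ is $\min_{c_m\neq0}m\cdot\alpha$. So its restriction to $\kk(U)$ depends only on the image $\nu\in C_Z$ of $\alpha$. We call this restriction $\ell_Z(\nu)$.

\begin{lem}\label{ChartLemma}
The map $\ell_Z$ is a continuous injection $C_Z\to U^{\trop}$ with the following properties.
\begin{enumerate}[label=(\alph*)]
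\item Each $v\in S$ is the image of a point of $C_Z\cap N_Z$.
\item For $0\neq f\in A$, the function $f^{\trop}\circ\ell_Z$ is the minimum of finitely many elements of $M_Z$.
\item If $a\in M_Z$ and $f\in F^a$, then $f^{\trop}(\ell_Z(\nu))\geq a\cdot\nu$. If $\theta_q$ survives on $Z$, then $\varphi_q(\ell_Z(\nu))=a(q)\cdot\nu$.
\item The value group of $\ell_Z(\nu)$ is $M_Z\cdot\nu$. In particular $M_Z$ has rank at most $n$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), take $\alpha$ to be a coordinate vector. Part (b) holds because a subset of $a+\bb{N}^S$ has finitely many minimal elements, and (c) is read off from \eqref{Expansion}. Parts (b) and (c) give (d), continuity and injectivity. The monomial valuations at $\fp$ are torus invariant and have log discrepancy zero for $\Omega\wedge\dlog t$. By \ref{Gauss}, $\ell_Z(\nu)\in U^{\trop}$ for rational $\nu$, and hence for all $\nu$.
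\end{proof}

\begin{lem}\label{Enlarge}
Let $S\subset S'$. Each component $Z'$ of $X_{S'}$ determines a component $Z$ of $X_S$ such that $N_Z$ is a saturated sublattice of $N_{Z'}$, $C_Z\subset C_{Z'}$, and $\ell_{Z'}$ extends $\ell_Z$. These assignments are compatible with further enlargement.
\end{lem}
\begin{proof}
In the regular local ring at $Z'$, the $t_v$ with $v\in S$ generate a prime which contains none of the other variables. Inverting the other variables turns $R_{S'}$ into a Laurent polynomial ring over $R_S$. So this prime comes from a component $Z$ of $X_S$. For $\alpha\in\bb{R}^S_{\geq0}$, the monomial valuations at $Z$ and at $Z'$ then have the same restriction to $\kk(U)$. Choose $\alpha$ with rationally independent coordinates and compare value groups using Lemma \ref{ChartLemma}(d). This shows that the projection $\bb{Z}^{S'}\to\bb{Z}^S$ maps $M_{Z'}$ onto $M_Z$, and the lemma follows.
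\end{proof}

\subsection{The Charts Exhaust $U^{\trop}$}

\begin{prop}\label{Separate}
There is a set $S_*$ such that $q\mapsto a(q)$ is injective for every $S\supset S_*$.
\end{prop}
\begin{proof}
Choose generators $f_1,\dots,f_k$ of $A$ and put $\|v\|=\max_j(-v(f_j))$. A nontrivial $v\in U^{\trop}$ has no center on $U$, so $\|v\|>0$. Define the density of a set $E\subset U^{\trop}(\bb{Z})$ to be
\[
\lim_{c\to\infty}c^{-n}\,\#\{v\in E\mid\|v\|\leq c\}
\]
when the limit exists. The whole of $U^{\trop}(\bb{Z})$ has finite density $\delta>0$. Put $E_Z=\ell_Z(C_Z\cap N_Z)$. Call a pair of components $(Z,Z')$ of $X_S$, possibly equal, \emph{thin} if $E_Z\cap E_{Z'}$ has density zero.

Suppose $a(q)=a(q')$ with $q\neq q'$. Choose $Z$ and $Z'$ on which $\theta_q$ and $\theta_{q'}$ respectively survive. By Lemma \ref{ChartLemma}(c), we have $\varphi_q\leq\varphi_{q'}$ on $E_Z$ and $\varphi_{q'}\leq\varphi_q$ on $E_{Z'}$. By Lemma \ref{Distinct} the pair $(Z,Z')$ is thin. By Lemma \ref{Enlarge}, a thin pair for $S$ determines a thin pair for every smaller set. It therefore suffices to find one $S_*$ with no thin pair.

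Suppose there is none. Take sets $S_1\subset S_2\subset\cdots$ exhausting the primitive points. By K\"onig's lemma there is a compatible sequence of thin pairs $(Z_j,Z_j')$. We claim that the density of $E_{Z_j}$ tends to $\delta$. The same then holds for $E_{Z'_j}$, which contradicts thinness for large $j$.

The ranks of the $N_{Z_j}$ are at most $n$, so after discarding some terms these lattices all equal one lattice $N$, of rank $r$ say. The charts glue to an injection $\ell$ from the convex cone $C=\bigcup_jC_{Z_j}$ to $U^{\trop}$. By Lemma \ref{ChartLemma}(a,b), it maps $C\cap N$ onto $U^{\trop}(\bb{Z})$, and the function $\nu\mapsto\|\ell(\nu)\|$ is convex. Hence $K=\{\nu\in C\mid\|\ell(\nu)\|\leq1\}$ is a convex set with nonempty interior, and for each $c>0$ the map $\ell$ gives a bijection
\[
cK\cap N\longrightarrow\{v\in U^{\trop}(\bb{Z})\mid\|v\|\leq c\}.
\]
The right side is finite. If $K$ were unbounded it would contain a ball swept along a ray, and so it would contain infinitely many points of $c^{-1}N$ for large $c$. Thus $K$ is bounded. Counting lattice points now gives $r=n$ and $\vol K=\delta$. The density of $E_{Z_j}$ is $\vol(K\cap C_{Z_j})$, which tends to $\vol K$. This proves the claim.
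\end{proof}

\subsection{The Fan of Tropical Theta Functions}\label{Fan}

From now on $S\supset S_*$. Then $\s{O}(X_S)$ has exactly one basis vector $e_a$ in each degree $a\in\Gamma_S:=\{a(q)\mid q\in I\}$. Each component $Z$ is thus an $n$-dimensional toric variety, possibly not normal, with cone $\sigma_Z=\bb{R}_{\geq0}\Gamma_Z$. The degree zero part of $R_{(\fp)}$ has residue field $\kk$, so we may and do take $c_m\in\kk$ in \eqref{Expansion}. Put $B_S=\bigcup_Z\sigma_Z\subset\bb{R}^S$.

\begin{lem}\label{FanLemma}
\begin{enumerate}[label=(\alph*)]
\item The cones $\sigma_Z$ and their faces form a fan, and $\Gamma_S\cap\sigma_Z=\Gamma_Z$.
\item Each cone of dimension $n-1$ lies in exactly two maximal cones.
\item Every point of $\sigma_Z\cap M_Z$ which lies in no cone of dimension at most $n-2$ belongs to $\Gamma_S$. There is $d\geq1$ with $d(\sigma_Z\cap M_Z)\subset\Gamma_S$ for all $Z$.
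\end{enumerate}
\end{lem}
\begin{proof}
(a) Since $X_S$ is reduced, $e_a^k$ is a nonzero multiple of $e_{ka}$. So $e_a$ is nonzero on $Z$ exactly when $a\in\sigma_Z$. Let $a\in\Gamma_{Z'}$ lie in the relative interior of a face $\rho$ of $\sigma_Z$. For $b\in\Gamma_Z\cap\rho$, the element $e_b$ divides a power of $e_a$, so it is nonzero on $Z'$. Hence $\rho\subset\sigma_{Z'}$, and $\sigma_Z\cap\sigma_{Z'}$ is a face of both cones. The cones correspond to the torus orbits of $X_S$.

(b) Let $O$ be an orbit of codimension one. The invariant generator of the dualizing sheaf restricts to an invariant volume form on each open orbit. It therefore has a simple pole along every toric divisor of the normalization. So $X_S$ is not smooth along $O$, and must be nodal there. The preimage of $O$ in the normalization is then a double cover of $O$, and its involution changes the sign of the residue. If only one component contained $O$, this preimage would be a single orbit. The involution would be a translation and would preserve the residue, a contradiction. So exactly two components contain $O$, and both are smooth along it.

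(c) Suppose $m\in M_Z$ lies in the interior of $\sigma_Z$. The character of weight $m$ on $Z$ vanishes along each orbit of codimension one. By (b), its extension by zero to the other components is regular in codimension one. It is therefore regular, by $S_2$, and $m\in\Gamma_S$.

Suppose instead that $m$ lies in the relative interior of a facet $\sigma_Z\cap\sigma_{Z'}$. Both components are smooth along the corresponding orbit. So the character restricts to a character of that orbit, which extends to a character on $Z'$. Together they vanish along all the other orbits of codimension one in $Z\cup Z'$, and we extend by zero as before. The last assertion holds because each monoid $\sigma_Z\cap M_Z$ is finitely generated.
\end{proof}

For $S_*\subset S\subset S'$, the projection $B_{S'}\to B_S$ is bijective from $\Gamma_{S'}$ to $\Gamma_S$, since both sets are copies of $I$. It is therefore bijective on rational points. It is rational and linear on each cone, so it is a homeomorphism. We identify all these spaces with $B:=B_{S_*}$, and we regard $I$ as a subset of $B$ whose positive multiples are dense.

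For $v\in U^{\trop}(\bb{Z})$, the function $q\mapsto\varphi_q(v)$ is a multiple of a coordinate on $B_S$ for suitable $S$. So it extends to a continuous homogeneous function $x\mapsto\varphi_x(v)$ on $B$. Lemma \ref{ChartLemma}(c) gives
\begin{equation}\label{Bilinear}
\varphi_x(\ell_Z(\nu))=x\cdot\nu\qquad\text{for }x\in\sigma_Z,\ \nu\in C_Z\cap N_Z.
\end{equation}

\section{The Mirror and its Extremal Structure Constants}\label{Disks}

\subsection{Counting Disks}\label{Counting}

We recall \cite[Construction 1.10]{KWY} for products of two theta functions. Analytic spaces are taken over $\kk$ with its trivial valuation.

Let $\sigma$ be a maximal cone of $\Sigma$, with lattice $N_\sigma$ and torus $T=N_\sigma\otimes\bb{G}_m$. Write $\trop:T^{\an}\to N_\sigma\otimes\bb{R}$ for the tropicalization map. Local equations for the boundary at the $0$-stratum of $\sigma$ identify the points of $U^{\an}$ specializing to that stratum with the preimage of the interior of $\sigma$. For an $n$-dimensional polytope $\s{G}$ in the interior of $\sigma$, let $G\subset U^{\an}$ be the preimage of $\s{G}$. A \emph{gluing} is an isomorphism $G\cong\trop^{-1}(\s{G})$ over $\s{G}$.

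Let $P_1,P_2,Q\in U^{\trop}(\bb{Z})$ with $P_1,P_2\neq0$. Choose $\sigma\ni Q$, a polytope $\s{G}$ which is sufficiently general and sufficiently close to the ray of $Q$, and a gluing. Let $\tilde Y$ be a toric blowup on which $P_1$ and $P_2$ are multiples of divisors $D_1$ and $D_2$. Let $T_Q\supset T$ be the toric variety whose fan is the ray of $-Q$. Glue $\tilde Y^{\an}$ to $T_Q^{\an}$ along $G$.

Over a complete algebraically closed extension of $\kk$, choose a scalar $\lambda$ with $0<|\lambda|<1$ and a point $\zeta\in G$. We require $-\log|\lambda|$ and the coordinates of $\trop\zeta$ to be rationally independent, so that $(\lambda,\zeta)$ lies over the skeleton of $M_{0,4}\times U$. Cover the projective line by the disks $\bb{D}_0=\{|s|\leq1\}$ and $\bb{D}_\infty=\{|s|\geq1\}$. For a curve class $\beta$ on $Y$, the structure constant $\chi(P_1,P_2,Q,\beta)$ is the number of maps $u$ from the projective line to the glued space such that:
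\begin{enumerate}[label=(\roman*)]
\item $u$ maps $\bb{D}_0$ to $\tilde Y^{\an}$, with class $\beta$. This disk meets the boundary only at $s=0$ and $s=\lambda$. There it meets the interiors of $D_1$ and $D_2$, with orders equal to the indices of $P_1$ and $P_2$.
\item $u$ maps $\bb{D}_\infty$ to $T_Q^{\an}$. This disk meets the boundary only at $s=\infty$, with order equal to the index of $Q$.
\item $u(1)=\zeta$.
\end{enumerate}
Fix a homomorphism $\kappa:N_1(Y,\bb{Z})\to\kk^\times$. The fiber $V$ of the mirror family over $\kappa$ has $\vartheta_0=1$ and
\[
\vartheta_{P_1}\vartheta_{P_2}=\sum_{Q,\beta}\chi(P_1,P_2,Q,\beta)\,\kappa(\beta)\,\vartheta_Q .
\]

We use the following results of \cite{KWY}; see Construction 1.10, Theorem 1.12 and the sections on convexity and on the vertex there. When $U$ contains a torus they go back to \cite{KY}.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The counts are finite and do not depend on $\sigma$, on $\s{G}$, on the gluing, or on $(\lambda,\zeta)$. The sum above is finite and defines a commutative associative algebra, and $V$ is normal of dimension $n$.
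\item\label{M2} Replacing $Y$ by a toric blowup does not change the disks. So it does not change $V$ or the $\vartheta_v$, once $\kappa$ is composed with the pushforward of curve classes.
\item\label{M3} Put $h(v)=v(H)$. The class of a disk is effective and satisfies $H\cdot\beta=h(P_1)+h(P_2)-h(Q)$. The terms with $\beta=0$ define the Stanley-Reisner ring $\kk[\Sigma]$, in which $\vartheta_{P_1}\vartheta_{P_2}$ is $\vartheta_{P_1+P_2}$ if $P_1,P_2$ share a cone and is $0$ otherwise. This ring is Gorenstein and slc.
\end{enumerate}
In \ref{M3} we assume, after a toric blowup, that each cone of $\Sigma$ is determined by its rays. Note that \ref{M3} leaves finitely many classes for given $P_1,P_2,Q$, so one choice of $\s{G}$ serves for all of them.

\subsection{Convexity}

The inequality below is the basic convexity property of \cite{KY,KWY}. We recall its proof because we need the case of equality.

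\begin{lem}\label{Slope}
Let $0\neq f\in A$, and let $u$ be a map as in \S\ref{Counting}. Suppose that on $G$, in the coordinates $z$ of the gluing, $f=cz^m(1+g)$ with $|g|<1$ and $m\cdot Q=f^{\trop}(Q)$. Then
\[
f^{\trop}(Q)\geq f^{\trop}(P_1)+f^{\trop}(P_2).
\]
If equality holds, then $f\circ u$ has no zeros on $\bb{D}_0\setminus\{0,\lambda\}$, and its orders at $0$ and $\lambda$ are $f^{\trop}(P_1)$ and $f^{\trop}(P_2)$.
\end{lem}
\begin{proof}
By (ii), $z^m\circ u$ is $s^{m\cdot Q}$ times a unit on $\bb{D}_\infty$. So $f\circ u$ has dominant term a multiple of $s^{m\cdot Q}$ on the circle $|s|=1$. The number of its zeros minus the number of its poles in $\bb{D}_0$ is therefore $f^{\trop}(Q)$. By (i), it is regular away from $0$ and $\lambda$, and its orders there are at least $f^{\trop}(P_1)$ and $f^{\trop}(P_2)$.
\end{proof}

For a given $f$ the hypothesis can always be arranged. Take $\s{G}$ to be a small neighborhood of a general point in a cone which contains $Q$ and on which $f^{\trop}$ is linear. So by \ref{M1}, $f^{\trop}$ is tropical in the sense of \S\ref{Results}. By homogeneity and continuity in $x$,
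\begin{equation}\label{Convex}
\varphi_x(Q)\geq\varphi_x(P_1)+\varphi_x(P_2)\qquad\text{for all }x\in B\text{, whenever }\chi(P_1,P_2,Q,\beta)\neq0 .
\end{equation}

\subsection{The Extremal Disk}

\begin{thm}\label{Extremal}
Let $S\supset S_*$, let $Z$ be a component of $X_S$, and let $\nu_1,\nu_2\in C_Z\cap N_Z$ be nonzero. Put $P_i=\ell_Z(\nu_i)$ and $Q=\ell_Z(\nu_1+\nu_2)$. Then
\[
\sum_\beta\chi(P_1,P_2,Q,\beta)=1.
\]
In particular the coefficient of $\vartheta_Q$ in $\vartheta_{P_1}\vartheta_{P_2}$ is nonzero, for every $\kappa$.
\end{thm}
\begin{proof}
We drop the subscript $Z$, write $C^\circ$ for the interior of $C$, and let $T=N\otimes\bb{G}_m$.

\emph{Step 1: an analytic chart.} Each $\nu\in C^\circ$ is the image of a vector with positive coordinates. So only finitely many exponents in \eqref{Expansion} satisfy a given upper bound on $m\cdot\nu$, locally uniformly in $\nu$. Reading $z^m$ as a character of $T$, the series \eqref{Expansion} therefore converges on $\trop^{-1}(C^\circ)\subset T^{\an}$. These expansions are unique and respect sums and products, so they define a map
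\[
\iota:\trop^{-1}(C^\circ)\to U^{\an}.
\]
A surviving $\theta_q$ has dominant term $z^{a(q)}$ on this domain, up to a constant. So the rational map $z:U\dashrightarrow T$ is defined along the image of $\iota$, and $z\circ\iota$ is the identity.

\emph{Step 2: the gluing.} For each essential $0$-stratum of $Y$, choose generators for the ring of an affine neighborhood which vanish at the stratum and include local equations for the boundary. The values of a valuation on these finitely many functions decide whether it is centered at the stratum, and they give its coordinates in the corresponding cone. By Lemma \ref{ChartLemma}(b) these values are piecewise linear on $C$. So there is an $n$-dimensional cone $C'\subset C$ containing $\nu_1+\nu_2$ which $\ell$ maps linearly into a maximal cone $\sigma$ of $\Sigma$. This identifies $N$ with $N_\sigma$, since both are dual to the value group of a general point of $\ell(C')$. Under this identification $Q=\nu_1+\nu_2$.

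Let $\s{G}$ be a small neighborhood of a general point of $C'$, as close to the ray of $Q$ as required. Write the chosen generators as quotients of elements of $A$. Shrinking $\s{G}$, we may assume that these elements, and the $\theta_q$ used to define $z$, have a single dominant term over $\s{G}$. We require this both for the expansion \eqref{Expansion} and for the expansion at the $0$-stratum. Then $z$ maps $G$ to $\trop^{-1}(\s{G})$ and $\iota$ maps $\trop^{-1}(\s{G})$ to $G$, both over $\s{G}$. The supremum norm on $G$ is attained on the valuations in $\s{G}$, so \eqref{Expansion} converges to $f$ uniformly on $G$. Hence $\iota\circ z$ is the identity of $G$. By \ref{M1} we may use $z$ as the gluing.

\emph{Step 3: existence.} Let $\nu=\trop\zeta\in\s{G}$, and consider the rational curve in $T$ given by
\[
\xi(s)=\zeta\cdot s^{\nu_1}\cdot\Big(\frac{s-\lambda}{1-\lambda}\Big)^{\nu_2}.
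\]
For $s\in\bb{D}_0\setminus\{0,\lambda\}$ we have
\[
\trop\xi(s)=\nu-\log|s|\cdot\nu_1-\log|s-\lambda|\cdot\nu_2\in\nu+C\subset C^\circ,
\]
and on the circle $|s|=1$ this equals $\nu$. So we may define $u=\iota\circ\xi$ on $\bb{D}_0\setminus\{0,\lambda\}$ and $u=\xi$ on $\bb{D}_\infty$. Conditions (ii) and (iii) hold.

For $|s|<|\lambda|$ write $\xi(s)=s^{\nu_1}\xi_1(s)$. Then $\trop\xi_1(s)$ is the constant $\nu-\log|\lambda|\cdot\nu_2$, which lies in $C^\circ$ and has rationally independent coordinates. For $0\neq f\in A$,
\[
f\circ u=\sum_mc_m\,s^{m\cdot\nu_1}\,\xi_1(s)^m .
\]
The least exponent $m\cdot\nu_1$ that occurs is $P_1(f)$. The terms $c_m\xi_1(0)^m$ contributing to this power of $s$ have distinct absolute values, so their sum is nonzero. Thus $f\circ u$ is meromorphic at $s=0$, of order exactly $P_1(f)$. It follows that $u$ extends over $s=0$, and that it meets $D_1$ over its generic point with the required order. The same argument applies at $s=\lambda$. So (i) holds for some class $\beta$.

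\emph{Step 4: uniqueness.} Let $u'$ satisfy (i)--(iii) for any class. If $\theta_q$ survives on $Z$, then $\varphi_q\circ\ell$ is linear, so equality holds for $\theta_q$ in Lemma \ref{Slope}. Apply this to the $\theta_q$ used to define $z$. We find that $z^m\circ u'$ is invertible on $\bb{D}_0\setminus\{0,\lambda\}$, with orders $m\cdot\nu_1$ and $m\cdot\nu_2$ at the punctures. It glues with the $m$-th coordinate of $u'|_{\bb{D}_\infty}$ to a rational function on the projective line. This function has the same divisor as $\xi^m$ and the same value at $s=1$, so it equals $\xi^m$. Thus $u'=u$ on $\bb{D}_\infty$. Since $z$ is an isomorphism on $G$, the maps $u'|_{\bb{D}_0}$ and $u|_{\bb{D}_0}$ agree on the circle $|s|=1$, and hence everywhere.
\end{proof}

\section{The Dual Pairing}\label{Pairing}

\subsection{Valuations on the Mirror}

For $F=\sum c_v\vartheta_v\in\s{O}(V)$ write $\Supp F=\{v\mid c_v\neq0\}$. For $x\in B$ and $F\neq 0$ define
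\begin{equation}\label{wx}
w_x(F):=\min_{v\in\Supp F}\varphi_x(v).
\end{equation}

\begin{prop}\label{Valuation}
The ring $\s{O}(V)$ is a domain, and each $w_x$ is a valuation on it.
\end{prop}
\begin{proof}
Let $F_1,F_2\neq0$. Choose $S\supset S_*$ so that every nonzero point of their supports is a multiple of a point of $S$, and choose $Z$ with $x\in\sigma_Z$. Both supports lie in $\ell_Z(C_Z\cap N_Z)$. By \eqref{Bilinear}, for general $y\in\sigma_Z$ the function $\varphi_y$ attains its minimum on $\Supp F_i$ at a single point $P_i=\ell_Z(\nu_i)$. Put $Q=\ell_Z(\nu_1+\nu_2)$, so that
\[
\varphi_y(Q)=\varphi_y(P_1)+\varphi_y(P_2).
\]
By \eqref{Convex}, no other pair of terms of $F_1$ and $F_2$ contributes $\vartheta_Q$ to the product. The pair $(P_1,P_2)$ contributes a nonzero coefficient, by Theorem \ref{Extremal} or because one $P_i$ is zero. So $F_1F_2\neq0$ and $w_y(F_1F_2)\leq w_y(F_1)+w_y(F_2)$. The reverse inequality is \eqref{Convex}. Letting $y$ tend to $x$ shows that $w_x$ is additive on products. The inequality for sums is clear.
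\end{proof}

\subsection{The Tropicalization of the Mirror}\label{MirrorTrop}

We next construct the volume form of $V$ and locate the $w_x$ in $V^{\trop}$. The method, degeneration to the Stanley-Reisner ring, is that of \cite{KY,KWY}. We add a second parameter to keep track of a tropical function.

\begin{prop}\label{MirrorRees}
\begin{enumerate}[label=(\alph*)]
\item There is a generator $\Omega_V$ of the dualizing sheaf of $V$ whose log discrepancies are all nonnegative. It is unique up to a scalar. There is a normal projective compactification $(\overline V,\partial\overline V)$ which is log canonical and has $\divi\Omega_V=-\partial\overline V$.
\item Let $V^{\trop}$ be the set of valuations of log discrepancy zero for this pair. For each tropical function $\psi$ on $U^{\trop}$ there are $w_1,\dots,w_k\in V^{\trop}(\bb{Z})$ such that
\[
\min_{v\in\Supp F}\psi(v)=\min_jw_j(F)\qquad\text{for all }0\neq F\in\s{O}(V).
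\]
If the left side is itself a valuation, one can take $k=1$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $\psi$, taking $\psi=0$ if only (a) is wanted. By \ref{M2} we may replace $Y$ by a toric blowup, and choose $H$ anew, so that $\psi$ is linear on the cones of $\Sigma$. Let $R'\subset\s{O}(V)[t_1^{\pm1},t_2^{\pm1}]$ be the free $\kk[t_1,t_2]$-module with basis
\[
\vartheta_v\,t_1^{h(v)}\,t_2^{-\psi(v)},\qquad v\in U^{\trop}(\bb{Z}).
\]
It is a $\bb{Z}^2$-graded subring, by \ref{M3} and because $\psi$ is tropical. Only the terms with $\beta=0$ remain modulo $t_1$, and $\psi$ is additive on those. So $R'/(t_1,t_2)=\kk[\Sigma]$.

Give $t_1$ a large positive weight and $t_2$ weight one. Since $h>0$ away from the origin, $R'$ becomes positively graded. Hence it is finitely generated and Gorenstein, because $\kk[\Sigma]$ is. For the same reason $R'/(t_1)$ and $R'/(t_2)$ are reduced. As $V$ is normal, so is $R'$. By \ref{Adjunction}, the pair $(\Spec R',\divi t_1t_2)$ is log canonical near the origin. The positive grading then makes it log canonical everywhere.

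Each $(n-1)$-dimensional face of a maximal cone of $\Sigma$ lies in a second maximal cone. Indeed, the residue of $\Omega$ on the corresponding curve has a simple pole, so it must have another pole. Consequently a generator of the dualizing module of $\kk[\Sigma]$ which is homogeneous for the fine grading has simple poles along all coordinate hyperplanes of every component. It is therefore invariant under the torus scaling the coordinates. Our $\bb{G}_m^2$ acts through that torus, since $h$ and $\psi$ are linear on cones. By the graded Nakayama lemma, the generator lifts to an invariant generator of $\omega_{R'}(\divi t_1t_2)$. Where $t_1t_2\neq0$ this lift has the form
\[
\Omega_V\wedge\dlog t_1\wedge\dlog t_2,
\]
with $\Omega_V$ a generator of $\omega_V$.

Every divisorial valuation on $V$ has a Gauss extension with a center on $\Spec R'$: give $t_2$ value zero and $t_1$ a large value. So $A_{\Omega_V}\geq0$ by \ref{Gauss}. Put $\overline V=\Proj R'/(t_2-1)$, graded by the exponent of $t_1$. Its boundary divisors come from the components of $\divi t_1$, so \ref{Gauss} shows that $\Omega_V$ has a simple pole along each of them. Any form which is regular on the smooth locus of $V$ and has nonnegative log discrepancies is a section of the trivial divisor $K_{\overline V}+\partial\overline V$. This proves (a), and shows that $\Omega_V$ and $V^{\trop}$ do not depend on $Y$, $H$ or $\psi$.

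For (b), consider the orders of vanishing along the components of the reduced divisor $\divi t_2$. They take the value $1$ on $t_2$ and $0$ on $t_1$. By \ref{Gauss} they are Gauss extensions of points $w_1,\dots,w_k\in V^{\trop}(\bb{Z})$. Let $b=\min_{v\in\Supp F}\psi(v)$. For large $c$, the element $Ft_1^ct_2^{-b}$ lies in $R'$ but not in $t_2R'$. Since this ideal is radical, $\min_j(w_j(F)-b)=0$. Finally, if $F\mapsto b$ is a valuation, then $t_2R'$ is prime and $k=1$.
\end{proof}

\subsection{The Duality Theorem}

\begin{thm}\label{Duality}
The map $x\mapsto w_x$ is a piecewise linear homeomorphism from $B$ onto $V^{\trop}$. Moreover:
\begin{enumerate}
\item For all $w\in V^{\trop}$ we have $w(\sum c_v\vartheta_v)=\min_{c_v\neq0}w(\vartheta_v)$.
\item For $q\in I$, the point $w_q$ is the unique element of $V^{\trop}(\bb{Z})$ with $w_q(\vartheta_v)=v(\theta_q)$ for all $v\in U^{\trop}(\bb{Z})$.
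\item The map $q\mapsto w_q$ is injective. Its image contains all integral points outside a polyhedral subset of codimension two, and it contains $d\cdot V^{\trop}(\bb{Z})$ for some $d\geq1$.
\end{enumerate}
\end{thm}
\begin{proof}
For $q\in I$, Propositions \ref{Valuation} and \ref{MirrorRees}(b), applied to $\psi=\varphi_q$, give $w_q\in V^{\trop}(\bb{Z})$. The valuation $w_x$ depends continuously on $x$, and $V^{\trop}$ is closed under pointwise limits of valuations because log discrepancy is lower semicontinuous \cite{JM}. So $w_x\in V^{\trop}$ for all $x\in B$.

The coordinates of $x\in B\subset\bb{R}^{S_*}$ are the numbers $w_x(\vartheta_v)$, $v\in S_*$. Thus $x\mapsto w_x$ is injective and has a continuous piecewise linear left inverse. It is therefore a homeomorphism onto a closed subset $B'\subset V^{\trop}$. In particular $V^{\trop}$ has dimension $n$, so $V$ has maximal boundary.

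The space $V^{\trop}$ is the cone over the dual complex of a dlt modification of $(\overline V,\partial\overline V)$. The minimal log canonical centers of this modification are $\bb{P}^1$-linked \cite[Theorem 4.40]{Kol13}. So they are all points, and any two are joined by a chain of one-dimensional centers. By adjunction, each one-dimensional center contains at most two of them. Let $W$ be the union of the open maximal cones of $V^{\trop}$ and of the open $(n-1)$-dimensional cones lying in two maximal cones. Then $W$ is a connected $n$-manifold, open and dense in $V^{\trop}$.

Let $B''\subset B'$ be the image of the cones of $B$ of dimension at most $n-2$. A closed set of this dimension does not disconnect an $n$-manifold \cite[Chapter IV]{HW}. So $W\setminus B''$ is connected, and it is still dense. By Lemma \ref{FanLemma}(b), $B'\setminus B''$ is an $n$-manifold without boundary. Invariance of domain shows that $B'\cap(W\setminus B'')$ is open in $W\setminus B''$. It is also closed there, and it is nonempty for dimension reasons. Hence $B'$ contains $W\setminus B''$, and so $B'=V^{\trop}$.

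Every $w\in V^{\trop}$ is thus given by the formula \eqref{wx}. This proves (1), and with it the uniqueness in (2). For (3), let $w_x$ be integral, and choose a component $Z$ of $X_{S_*}$ with $x\in\sigma_Z$. By \eqref{Bilinear}, $x\cdot\nu\in\bb{Z}$ for all $\nu\in C_Z\cap N_Z$. These points generate $N_Z$, so $x\in M_Z$. Lemma \ref{FanLemma}(c) now gives $dx\in I$, and gives $x\in I$ unless $w_x\in B''$.
\end{proof}

The formula \eqref{wx} also shows that $\langle kv,w\rangle=k\langle v,w\rangle$ for integers $k\geq0$. So the pairing extends to rational $v$.

\subsection{Symmetry of the Pairing}

Suppose $V$ is smooth. By Proposition \ref{MirrorRees}(a) and Theorem \ref{Duality}, it satisfies the hypotheses of \S\ref{Setup}. Let $U'$ be any fiber of its mirror family over the open torus, with theta functions $\vartheta'_w$ for $w\in V^{\trop}(\bb{Z})$.

\begin{thm}\label{Symmetry}
There is a unique bijection $v\mapsto v'$ from $U^{\trop}(\bb{Z})$ to $(U')^{\trop}(\bb{Z})$ such that $v'(\vartheta'_w)=w(\vartheta_v)$ for all $w\in V^{\trop}(\bb{Z})$.
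\end{thm}
\begin{proof}
The basis $(\vartheta_v)$ is valuatively independent by Theorem \ref{Duality}(1). We may therefore apply Theorem \ref{Duality} to $V$ and this basis. We obtain a unique injection $v\mapsto v'$ with the stated property, and it commutes with positive multiples.

Let $p\in(U')^{\trop}(\bb{Z})$. There are $e\geq1$ and $v_1\in U^{\trop}(\bb{Z})$ with $v_1'=ep$. For every $q\in I$,
\[
v_1(\theta_q)=w_q(\vartheta_{v_1})=e\cdot p(\vartheta'_{w_q})\in e\bb{Z}.
\]
By valuative independence, $v=v_1/e$ takes integer values on all of $A$. So $v\in U^{\trop}(\bb{Z})$ and $v'=p$.
\end{proof}

\section{Toric Constructions in Any Dimension}\label{Applications}

Throughout this section $d$ is the integer of Theorem \ref{Duality}(3).

\subsection{Tropical Functions}

A tropical function is \emph{indecomposable} if, whenever it is the minimum of finitely many tropical functions, it equals one of them.

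\begin{thm}\label{TropicalFunctions}
For an integral piecewise linear function $\psi$ on $U^{\trop}$, the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $\psi$ is tropical;
\item $\psi=\min_j\langle\cdot,w_j\rangle$ for finitely many $w_j\in V^{\trop}(\bb{Z})$;
\item $d\psi=f^{\trop}$ for some $0\neq f\in\s{O}(U)$.
\end{enumerate}
The indecomposable tropical functions are exactly the $\langle\cdot,w\rangle$ with $w\in V^{\trop}(\bb{Z})$.
\end{thm}
\begin{proof}
Proposition \ref{MirrorRees}(b) shows that (a) implies (b). Given (b), with the $w_j$ distinct, write $dw_j=w_{q_j}$. Then $f=\sum_j\theta_{q_j}$ satisfies (c). Lemma \ref{Slope} shows that (c) implies (a).

By (b), an indecomposable tropical function has the form $\langle\cdot,w\rangle$. Conversely, suppose $\langle\cdot,w\rangle=\min_i\psi_i$ with each $\psi_i$ tropical, and write $\psi_i=\min_j\langle\cdot,w_{ij}\rangle$. Some $\langle\cdot,w_{ij}\rangle$ agrees with $\langle\cdot,w\rangle$ on an $n$-dimensional cone. Lemma \ref{Distinct}, applied after multiplying by $d$, gives $w_{ij}=w$. Then $\psi_i=\langle\cdot,w\rangle$.
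\end{proof}

\subsection{Line Bundles and Polytopes}

Let $\overline U$ be a normal variety containing $U$ as a dense open subset. Suppose the divisorial part of $\overline U\setminus U$ consists of divisors $D_1,\dots,D_r$ along which $\Omega$ has poles, and let $v_1,\dots,v_r$ be the corresponding points of $U^{\trop}(\bb{Z})$. Valuative independence and Theorem \ref{Duality}(2) immediately give the following.

\begin{cor}
For integers $a_i$, the space $H^0(\overline U,\s{O}(\sum a_iD_i))$ has a basis consisting of the $\theta_q$ for which $w_q$ lies in
\[
\{w\in V^{\trop}\mid w(\vartheta_{v_i})\geq-a_i\text{ for all }i\}.
\]
\end{cor}

For example, let $\s{W}=\sum_i\vartheta_{v_i}$ be the Landau-Ginzburg potential of $\overline U$. The cone $\{w(\s{W})\geq0\}$ describes the regular functions on $\overline U$, and the polytope $\{w(\s{W})\geq-1\}$ describes the anticanonical sections. For cluster varieties these statements are in \cite{GHKK,CMMM}.

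\subsection{Minkowski Sums}

\begin{dfn}[cf.\ \cite{Man}]
For a finite set $E\subset U^{\trop}(\bb{Z})$, let $\Conv(E)$ be the set of rational $v\in U^{\trop}$ such that $\langle v,w\rangle\geq\min_{P\in E}\langle P,w\rangle$ for all $w\in V^{\trop}$. The \emph{Newton polytope} of $0\neq F\in\s{O}(V)$ is $\Newt(F):=\Conv(\Supp F)$.
\end{dfn}

Let $F_1,F_2\neq0$, and choose $S$ as in the proof of Proposition \ref{Valuation}. Write $+_Z$ for addition in the chart $\ell_Z$. The following extends the Minkowski sum formulas of \cite[\S5]{Man}, and it involves only the finitely many components of $X_S$.

\begin{cor}
$\Newt(F_1F_2)=\Conv\{P_1+_ZP_2\mid P_i\in\Supp F_i,\ Z\text{ a component of }X_S\}$.
\end{cor}
\begin{proof}
Fix $x\in B$. By Theorem \ref{Extremal} and \eqref{Convex}, $\varphi_x(P_1+_ZP_2)\geq\varphi_x(P_1)+\varphi_x(P_2)$ for every $Z$. By \eqref{Bilinear}, equality holds when $x\in\sigma_Z$. So the minimum of $\varphi_x$ on the set in braces is $w_x(F_1)+w_x(F_2)=w_x(F_1F_2)$, which is its minimum on $\Supp(F_1F_2)$. By Theorem \ref{Duality}, every $w\in V^{\trop}$ has the form $w_x$.
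\end{proof}

\subsection{Missing Integral Points}

For $n\leq2$, Theorem \ref{Duality}(3) says that $I=V^{\trop}(\bb{Z})$, since the origin is the label of the constant function. In dimension three this can fail.

\begin{eg}\label{Missing}
Let $U$ be the quotient of $\bb{G}_m^3$ by the free involution $(x,y,z)\mapsto(x^{-1},y^{-1},-z)$. The standard volume form descends, and $U$ satisfies the hypotheses of \S\ref{Setup}. Each $v\in U^{\trop}$ is the restriction of a monomial valuation, with weights $(a,b,c)$ say.

The function $z^2$ is a unit on $U$. Every $\theta_q$ in its expansion satisfies $(\theta_q/z^2)^{\trop}\geq0$, so $\theta_q/z^2$ has no poles on $Y_0$ and is constant. Thus $z^2$ is a scalar multiple of some $\theta_q$. The invariant functions $x+x^{-1}$ and $z(x-x^{-1})$ have values $-|a|$ and $c-|a|$. So $c$ is an integer whenever $v$ is integral, and $\varphi_q(v)=2c$ is then even. By \eqref{wx}, the point $w=w_q/2$ lies in $V^{\trop}(\bb{Z})$.

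Suppose $f\in\s{O}(U)$ had $f^{\trop}=\langle\cdot,w\rangle$. Then $f^2/z^2$ would be constant, so $f$ would be a multiple of $z$. But $z$ is not invariant. Hence no basis of $\s{O}(U)$ can be labelled by all of $V^{\trop}(\bb{Z})$ compatibly with the pairing, and the integer $d$ in Theorems \ref{Duality} and \ref{TropicalFunctions} cannot always be taken to be $1$.
\end{eg}

\begin{thebibliography}{CMMM}

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BHJ]{BHJ} S.~Boucksom, T.~Hisamoto, and M.~Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017), 743--841.

\bibitem[BL]{BL} H.~Blum and Y.~Liu, \emph{Valuative independence for Calabi-Yau varieties}, arXiv:2604.27890.

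\bibitem[CMMM]{CMMM} M.-W.~Cheung, T.~Magee, T.~Mandel, and G.~Muller, \emph{Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.

\bibitem[Fei]{Fei} J.~Fei, \emph{Theta functions and intrinsic mirrors of Laurent phenomenon algebras}, arXiv:2611.32571.

\bibitem[FG]{FG} V.~Fock and A.~Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 865--930.

\bibitem[GHK]{GHK} M.~Gross, P.~Hacking, and S.~Keel, \emph{Mirror symmetry for log Calabi-Yau surfaces I}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{122} (2015), 65--168.

\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel, and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018), 497--608.

\bibitem[HW]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem[JM]{JM} M.~Jonsson and M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012), 2145--2209.

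\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Mathematics, vol. 200, Cambridge University Press, 2013.

\bibitem[Kol23]{Kol23} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge Tracts in Mathematics, vol. 231, Cambridge University Press, 2023.

\bibitem[KWY]{KWY} S.~Keel, L.~White, and T.~Y.~Yu, \emph{Log Calabi-Yau mirror symmetry and non-archimedean disks}, arXiv:2411.04067.

\bibitem[KY]{KY} S.~Keel and T.~Y.~Yu, \emph{The Frobenius structure theorem for affine log Calabi-Yau varieties containing a torus}, Ann. of Math. (2) \textbf{198} (2023), 419--536.

\bibitem[LZ]{LZ} J.~Lai and Y.~Zhou, \emph{Mirror symmetry for log Calabi-Yau surfaces II}, arXiv:2201.12703.

\bibitem[Man]{Man} T.~Mandel, \emph{Tropical theta functions and log Calabi-Yau surfaces}, Selecta Math. (N.S.) \textbf{22} (2016), 1289--1335.

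\end{thebibliography}

\end{document}
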